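\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\on}{\operatorname}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\renewcommand{\gg}{\mathfrak{g}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gu}{\mathfrak{u}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Bunt}{\widetilde{\on{Bun}}}
\newcommand{\Funct}{\on{Funct}}
\newcommand{\SL}{\on{SL}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Ad}{\on{Ad}}
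\newcommand{\ev}{\on{ev}}
\newcommand{\RG}{\on{R\Gamma}}
\renewcommand{\H}{{\on{H}}}
\newcommand{\pD}{{}^p\!\on{D}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step {#1}}.}

\newtheorem{Lm}{Lemma}[section]
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pp}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\begin{document}

\title[Fourier coefficients of metaplectic cusp forms]{Fourier coefficients of metaplectic cusp forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split semisimple simply-connected group over the function field of a curve over $\Fq$, of characteristic prime to the order of the Weyl group. We bound the Whittaker coefficients of cusp forms on the metaplectic covers of $G$, of any degree and any level. For minuscule indices $D$ we obtain square-root cancellation up to a factor $b^{\deg D}$, where $b$ depends only on the root system. For $G=\SL_r$ and square-free indices this is the Ramanujan bound $|D|^{\epsilon}$, as soon as $q$ is large in terms of $r$ and $\epsilon$. The proof uses neither Hecke operators nor $L$-functions. It bounds the Fourier coefficients along any parabolic in terms of the dimension of a stack of Higgs bundles.
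\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{} In this paper we estimate the Fourier coefficients of cusp forms on metaplectic groups over function fields. For covers of $\SL_r$ of arbitrary degree we prove the Ramanujan bound at square-free indices, provided the field of constants is large.

To explain the problem, let $F$ be the function field of a curve over $\Fq$, let $n\mid q-1$, and let $f$ be a cusp form on the $n$-fold cover of $\SL_2$ over $F$. Its Fourier coefficients $a_f(D)$ are indexed essentially by effective divisors $D$. Normalize them to be bounded in mean square, and set $|D|=q^{\deg D}$. The trivial bound is then $|D|^{1/2}$, and one expects that
\begin{equation}
\label{Ramanujan}
a_f(D)=O(|D|^{\epsilon})\quad\mbox{for $D$ square-free}.
\end{equation}
For $n=1$ the coefficients are Hecke eigenvalues, and (\ref{Ramanujan}) is a theorem of Drinfeld \cite{Dr}. For $n=2$ their squares are central values of $L$-functions \cite{W}, and (\ref{Ramanujan}) is a case of the Lindel\"of hypothesis. Altu\u{g} and Tsimerman \cite{AT} proved it in this way over $\Fq(T)$. Over $\mathbb Q$ it is open; the first exponent below $1/4$ is due to Iwaniec \cite{Iw}.

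For $n\ge 3$ neither method is available. Whittaker models are not unique \cite{KP}, the Hecke relations do not determine the coefficients, and no formula in terms of $L$-values is known. Weil's estimate for Kloosterman sums leads to the exponent $1/4$. We know of no earlier improvement of it for general cusp forms, over any global field.

\subsubsection{} For Eisenstein series more is known. Lysenko (\cite{L}, Section~7) expressed their Whittaker coefficients, for covers of $\SL_2$, through the cohomology of the perverse sheaves of \cite{BFS}. He proposed to view the result as a generalization of the central value of an abelian $L$-function. See also \cite{SW} for the related multiple Dirichlet series. From this point of view (\ref{Ramanujan}) is the Lindel\"of hypothesis for the cuspidal analogs of these values.

We attach no particular sheaf to a cusp form. We write it as a combination of trace functions of sheaves supported on small substacks of the moduli stack of $G$-torsors. A Fourier coefficient is then computed by the cohomology of an affine space, whose dimension grows linearly with $\deg D$. The sheaf on this space is pulled back from the moduli stack, and this forces the critical points of the additive character to be Higgs bundles of a special shape. For square-free $D$ the Hitchin map shows that they form a variety of bounded dimension. It follows that the cohomology vanishes beyond a bounded distance above the middle degree. A second argument shows that the Betti numbers grow at most exponentially, at a rate independent of $q$, of the curve, of the level and of the cover.

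\subsubsection{} Several ideas come from earlier work. Nadler and Taylor \cite{NT} used hyperbolic localization to identify the first Whittaker coefficient of a sheaf with nilpotent singular support with a microstalk, in characteristic zero. Related results are in \cite{FR} and, in the twisted setting, in \cite{Bo}. The application of Braden's theorem to bundles with level structure is from \cite{DG}, and our auxiliary variables are those of dimensional reduction \cite{Da}. Bounding an exponential sum by the dimension of a critical locus is the method of Katz \cite{K2}, and our treatment of Betti numbers follows \cite{K3}. Sawin \cite{Sa} used singular support to bound the values of automorphic forms. The new point here is an estimate that holds for arbitrary sheaves and is uniform in the index of the coefficient.

\section{Main results}
\label{Section_main}

\subsubsection{Notations} Let $k=\Fq$ be of characteristic $p$. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $k$, with canonical bundle $\Omega$, function field $F$ and ring of adeles $\A_F$. For a closed point $x$ set $q_x=q^{\deg x}$.

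Let $G$ be a split semisimple simply-connected group over $k$ with Lie algebra $\gg$. Fix $T\subset B\subset G$. Write $W$ for the Weyl group, $\check\alpha_i$ ($i\in\cI$) for the simple roots, and $\check\rho$ for the half sum of the positive roots. If $\lambda$ is a dominant coweight of the adjoint group, $\lambda^{\flat}$ denotes the smallest dominant coweight congruent to $\lambda$ modulo the coroot lattice. It is zero or minuscule. The twist of a representation $V$ by a torsor $\cF$ is denoted $V_{\cF}$.

Fix a nontrivial character $\psi: k\to\CC^*$, a prime $\ell\ne p$, and an isomorphism $\Qlb\simeq\CC$. All functors on sheaves are derived, and $\pD$ refers to the perverse t-structure. A character $\chi$ of the group of $k$-points of a split torus defines a Kummer sheaf $\cK_{\chi}$. When the torus is $\Gm$, we write $\cJ_{\chi}$ for the $*$-extension of $\cK_{\chi}$ to $\A^1$.

\subsubsection{Covers} Let $\Sigma$ be an effective divisor on $X$. Let $\Bun_G$ be the stack of $G$-torsors on $X$, and $\Bun_{\Sigma}$ the stack of $G$-torsors trivialized over $\Sigma$. Fix a line bundle $\cL$ on $\Bun_G$, and let $\Bunt_{\Sigma}\to\Bun_{\Sigma}$ be the associated $\Gm$-torsor. Denote by $\Funct_c$ the space of finitely supported complex functions on the set of isomorphism classes in $\Bunt_{\Sigma}(k)$.

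Suppose that $G$ is simple and $\cL$ generates the Picard group, as in \cite{L}. Then this set is $G(F)\backslash\tilde G/K_{\Sigma}$. Here $\tilde G$ is the extension of $G(\A_F)$ by $k^*$ given by the canonical extension of \cite{BD}, and $K_{\Sigma}$ is the principal congruence subgroup. The functions that transform under $k^*$ by a character of order $n$ are the genuine functions on the $n$-fold cover. Cusp forms have finite support (\cite{H}; \cite{MW}, I.2.9). So $\Funct_c$ contains all cusp forms of level $\Sigma$ on all these covers.

\subsubsection{Fourier coefficients} Let $P=MU$ be a standard parabolic, and $\gu=\on{Lie}U$. Fix an integer $h>0$ and a cocharacter $\gamma$ of $T$ such that $\<\gamma,\check\alpha_i\>$ equals $0$ for the simple roots of $M$ and $h$ for the other simple roots. Then $\gu=\oplus_{j\ge 1}\gu_j$, where $\gamma$ acts on $\gu_j$ with weight $hj$.

Let $\cF_M$ be an $M$-torsor on $X$ trivialized over $\Sigma$. Let $\cA$ be the stack of $P$-torsors $\cF_P$ equipped with an isomorphism $\cF_P/U\simeq\cF_M$ and a compatible trivialization over $\Sigma$. It is smooth, and
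\begin{equation}
\label{dim_A}
\dim\cA=-\deg\gu_{\cF_M}+(g-1+\deg\Sigma)\dim U.
\end{equation}
It is the quotient of an affine space by a connected unipotent group (Section~\ref{Section_A}). Hence $\cL$ is trivial on $\cA$, and the map $\cA\to\Bun_{\Sigma}$ has a lift $\sigma:\cA\to\Bunt_{\Sigma}$, unique up to $k^*$. We choose one.

A point of $\cA$ defines a class in $\H^1(X,(\gu_1)_{\cF_M}(-\Sigma))$. So, by Serre duality, a section
$$
\omega\in\H^0(X,(\gu_1^*)_{\cF_M}\otimes\Omega(\Sigma))
$$
defines a function $\ev_{\omega}:\cA\to\A^1$.

\begin{Def} The normalized Fourier coefficient of $f\in\Funct_c$ is
$$
a_f(\cF_M,\omega)=q^{-\frac12\deg\gu_{\cF_M}}\; q^{-\dim\cA}\sum_{a\in\cA(k)}\frac{f(\sigma(a))\,\psi(-\ev_{\omega}(a))}{|\Aut(a)|}.
$$
\end{Def}

In adelic terms this is the usual integral
$$
\delta_P(m)^{-1/2}\int_{U(F)\backslash U(\A_F)}f(u\tilde m)\,\psi_{\omega}(u)^{-1}du,
$$
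where $m\in M(\A_F)$ represents $\cF_M$, and $\tilde m\in\tilde G$ is a lift of $m$.

\subsubsection{Whittaker coefficients} Take $P=B$. Then $\omega$ is a collection of sections $\omega_i$ of the line bundles $\check\alpha_i(\cF_T)^{-1}\otimes\Omega(\Sigma)$. Call $\omega$ non-degenerate if all the $\omega_i$ are nonzero. In this case let $D_i$ be the divisor of $\omega_i$, and let $D=\sum_i D_i$. For $x\in X$ let $\lambda_x$ be the dominant coweight of the adjoint group such that $\<\lambda_x,\check\alpha_i\>=\on{ord}_x\omega_i$ for all $i$. Our main result is the following.

\begin{Th}
\label{Th_Whit}
There is a constant $b\ge 1$, depending only on the root system of $G$, with the following property. Assume that $p$ does not divide $|W|$. For any $X,\Sigma,\cL$ and any $f\in\Funct_c$ there is a constant $c_f$ such that
$$
|a_f(\cF_T,\omega)|\le c_f\; b^{\deg D}\prod_x q_x^{\frac12\<\lambda_x-\lambda_x^{\flat},\,\check\rho\>}
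$$
for all $\cF_T$ and all non-degenerate $\omega$.
\end{Th}

The trivial bound is a constant times $\prod_x q_x^{\<\lambda_x,\check\rho\>}$. Theorem~\ref{Th_Whit} at least halves its exponent, and removes it when every $\lambda_x$ is zero or minuscule. The price is the factor $b^{\deg D}=|D|^{\log b/\log q}$.

For $G=\SL_r$ the coweight $\lambda_x$ is zero or minuscule exactly when $x$ has multiplicity at most one in $D$. For $G=\SL_2$ the number $\<\lambda_x-\lambda_x^{\flat},\check\rho\>$ is the integer part of $\frac12\on{ord}_xD$. This gives the following.

\begin{Cor}
\label{Cor_Ram}
Let $r\ge 2$ and $\epsilon>0$. Assume that $p>r$ and $q\ge b^{1/\epsilon}$, where $b$ is the constant for $\SL_r$. Let $f$ be a cusp form of any level on a cover of $\SL_r$ of any degree $n\mid q-1$, and let $\omega$ be non-degenerate.\\
i) One has $a_f(\cF_T,\omega)=O(|D|^{\epsilon})$ for $D$ square-free. More generally, this holds when $D$ is bounded by the sum of a square-free divisor and a fixed one.\\
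ii) If $r=2$ and $D=D'+2D''$ with $D'$ square-free and $D''\ge 0$, then $a_f(\cF_T,\omega)=O(|D|^{\epsilon}|D''|^{1/2})$.
\end{Cor}

\begin{Rem} The exponent $1/2$ in ii) cannot be lowered. It is attained by the cuspidal theta functions on the double cover \cite{GPS}.
\end{Rem}

\subsubsection{General parabolics} Let $\cC(\cF_M,\omega)$ be the stack of pairs $(\cF_P,\varphi)$, where $\cF_P\in\cA$ and
$$
\varphi\in\H^0(X,\gg^*_{\cF_P}\otimes\Omega(\Sigma))
$$
is a Higgs field whose restriction to $\gu_{\cF_P}$ is the composition of $\gu_{\cF_P}\to(\gu_1)_{\cF_M}$ with $\omega$.

Over $\bar k$ the torsor $\cF_M$ admits reductions to $B\cap M$. Its {\it height} $d(\cF_M)$ is the least integer $d$ for which there is such a reduction whose induced $T$-torsor $\cF_T$ satisfies $|\deg\check\alpha(\cF_T)|\le d$ for all roots $\check\alpha$ of $G$. The next result holds in any characteristic.

\begin{Th}
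\label{Th_P}
There is a constant $b\ge 1$, depending only on the root system of $G$, with the following property. For any $X,\Sigma,\cL$ and any $f\in\Funct_c$ there is a constant $c_f$ such that
$$
|a_f(\cF_M,\omega)|\le c_f\; b^{\,d(\cF_M)}\; q^{\frac12\dim\cC(\cF_M,\omega)}
$$
for all $P$, $\cF_M$ and $\omega$.
\end{Th}

In Section~\ref{Section_vanishing} we prove a general vanishing theorem. In Section~\ref{Section_sheaves} we reduce Theorem~\ref{Th_P} to two statements on cohomology, which are proved in Sections~\ref{Section_degrees} and \ref{Section_Betti}. In Section~\ref{Section_B} we estimate $\dim\cC$ for $P=B$ and deduce Theorem~\ref{Th_Whit}.

\subsubsection{} Our constant $b$ is effective but large, and we obtain nothing for small $q$. The following questions remain open.
\begin{itemize}
\item[1)] For $\SL_2$, can $b^{\deg D}$ be replaced by $2^{\deg D}$ times a power of $\deg D$? For $n=1$ and $D$ square-free, $2^{\deg D}$ is the bound given by \cite{Dr}.
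\item[2)] Does (\ref{Ramanujan}) hold for all $\epsilon>0$ when $q$ is fixed and $n\ge 3$?
\item[3)] Can the factor at $x$ in Theorem~\ref{Th_Whit} be omitted when $\lambda_x$ is small compared with the degree of the cover? Our proof does not see this degree.
\end{itemize}

\section{A vanishing theorem}
\label{Section_vanishing}

\subsection{Hyperbolic localization} In this section we work over $\bar k$. Let $\Gm$ act on a smooth affine variety $Z$. A function $v$ has weight $m$ if $v(\tau z)=\tau^mv(z)$. Let $Z^0$ be the fixed locus. Let $Z^+$ and $Z^-$ be the loci where $\tau z$ has a limit as $\tau\to 0$ and as $\tau\to\infty$, respectively. We have the inclusions $p^{\pm}:Z^{\pm}\to Z$ and the limit maps $q^{\pm}:Z^{\pm}\to Z^0$.

The fibre of $q^+$ over a fixed point $o$ is the {\it attracting cell} of $o$. It is a closed subvariety, isomorphic to the sum of the positive weight spaces of $T_oZ$ \cite{BB}.

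A complex $K$ on $Z$ is {\it weakly equivariant} if its inverse image under the action map is the exterior product of a Kummer sheaf with $K$. For such $K$, Braden's theorem \cite{Br} gives
\begin{equation}
\label{Braden}
q^+_!(p^+)^*K\simeq q^-_*(p^-)^!K.
\end{equation}

We also use the following estimate. If $Q\in\pD^{\le m}(Z)$ has support of dimension $\le e$, then
\begin{equation}
\label{support}
\H^i_c(Z,Q)=0\quad\mbox{for}\quad i>m+e.
\end{equation}
Indeed, the $j$-th cohomology sheaf of $Q$ has support of dimension at most $\min(m-j,e)$, so it contributes only to degrees $i\le j+(m-j)+e$.

\subsection{Statement} Let $\cX$ be a smooth connected affine variety with a $\Gm$-action, $o$ a fixed point, and $A$ its attracting cell. Let $v$ be a function on $A$ of weight $h>0$. Let $\pi:\cX\to\cY$ be a smooth morphism to a smooth algebraic stack.

Say that a complex $K$ on $\cX$ {\it comes from} $\cY$ if there are a smooth surjection $Y'\to\cY$ from a scheme and a complex $K'$ on $Y'$ such that, over $\cX\times_{\cY}Y'$, the complex $K$ becomes the tensor product of $K'$ with a local system.

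Let $C\subset T^*\cX|_A$ be the variety of covectors that vanish on the relative tangent space of $\pi$ and restrict to $dv$ on $A$.

\begin{Pp}
\label{Pp_vanishing}
Let $K\in\pD^{\le\dim\cX+c}(\cX)$ be weakly equivariant, and assume that $K$ comes from $\cY$. Then for every $\chi$
$$
\H^i_c(A,K\otimes v^*\cJ_{\chi})=0\quad\mbox{for}\quad i>\dim A+\dim C+c+1.
$$
\end{Pp}

\begin{proof}
\Step 1 Set $s=\dim\cX-\dim A$. Choose homogeneous functions $w_1,\ldots,w_s$ on $\cX$, of weights $m_i\le 0$ and vanishing at $o$, whose differentials at $o$ are linearly independent. They vanish on $A$. The set of points of $A$ where the $dw_i$ are dependent is closed, is $\Gm$-stable and does not contain $o$. So it is empty, and the $dw_i$ form a basis of the conormal bundle of $A$.

Extend $v$ to a function of weight $h$ on $\cX$. Let $Z=\cX\times\A^s$, and give the coordinate $z_i$ of $\A^s$ the weight $h-m_i>0$. The function
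$$
\Phi=v+\sum_i z_iw_i
$$
on $Z$ has weight $h$. The attracting cell of $(o,0)$ is $Z_A=A\times\A^s$, and $\Phi=v$ on it.

At a point of $Z_A$ we have $d\Phi=dv+\sum z_idw_i$, which is a covector on $\cX$. This identifies $Z_A$ with the variety of all covectors along $A$ that restrict to $dv$. The morphism
$$
(\pi,\Phi):Z\to\cY\times\A^1
$$
is smooth exactly where $d\Phi$ is nonzero on the relative tangent space of $Z\to\cY$. Hence the points of $Z_A$ where it is not smooth form a closed subset isomorphic to $C$.

\Step 2 Let $K_Z$ be the inverse image of $K$ on $Z$. It lies in $\pD^{\le m}$, where $m=\dim\cX+c+s$. Let $j$ be the inclusion of the open set $\Phi\ne 0$. Define $Q$ by the distinguished triangle
\begin{equation}
\label{triangle}
K_Z\otimes\Phi^*\cJ_{\chi}\to j_*(j^*K_Z\otimes\Phi^*\cK_{\chi})\to Q.
\end{equation}
The middle term lies in $\pD^{\le m}$, because $j$ is affine. The first term lies in $\pD^{\le m+1}$, because $*$-restrictions are right t-exact and the stalks of $\cJ_{\chi}$ are in degrees $0$ and $1$. So $Q\in\pD^{\le m}$.

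On $Y'\times\A^1$ the K\"unneth formula shows that $K'\boxtimes\cJ_{\chi}$ is the $*$-extension of $K'\boxtimes\cK_{\chi}$. By smooth base change, $Q$ vanishes wherever $(\pi,\Phi)$ is smooth. By Step~1, the restriction of $Q$ to $Z_A$ is supported on $C$. Now (\ref{support}) gives
$$
\H^i_c(Z_A,Q)=0\quad\mbox{for}\quad i>m+\dim C.
$$

\Step 3 The middle term of (\ref{triangle}) is weakly equivariant. Since $\Phi$ has positive weight, it vanishes on $Z^-$. So the $!$-restriction of the middle term to $Z^-$ is zero. Taking the stalk of (\ref{Braden}) at $(o,0)$, we see that the middle term has no compactly supported cohomology on $Z_A$. Therefore
$$
\H^i_c(A,K\otimes v^*\cJ_{\chi})\simeq\H^{i+2s}_c(Z_A,K_Z\otimes\Phi^*\cJ_{\chi})\simeq\H^{i+2s-1}_c(Z_A,Q),
$$
where we omit Tate twists. The last group vanishes for $i>m-2s+\dim C+1$, and $m-2s=\dim A+c$.
\end{proof}

\begin{Rem}
\label{Rem_cone}
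Let $\tau\in\Gm$ act on covectors by transport followed by multiplication by $\tau^h$. The identification of Step~1 is equivariant for this action. So, whenever $C$ is $\Gm$-stable and nonempty, the action contracts it to a single point, which lies on each of its irreducible components.
\end{Rem}

\section{Sheaves computing the Fourier coefficients}
\label{Section_sheaves}

\subsection{An affine space over $\cA$}
\label{Section_A}
Fix $P,\cF_M,\omega$. Write $d=d(\cF_M)$, $\cC=\cC(\cF_M,\omega)$ and $\ev=\ev_{\omega}$.

For $\Sigma'\ge\Sigma$ let $\cA_{\Sigma'}$ classify the $P$-torsors $\cF_P$ with an isomorphism $\cF_P/U\simeq\cF_M$ and a compatible isomorphism $\cF_P\simeq\cF_M\times^MP$ over $\Sigma'$. Thus $\cA_{\Sigma}=\cA$. For $\Sigma''\ge\Sigma'$ the map $\cA_{\Sigma''}\to\cA_{\Sigma'}$ is a torsor under a connected unipotent group.

The element $\gamma(\tau)$ is central in $M$, so it is an automorphism of $\cF_M$ and of $\cF_M\times^MP$. Composing the two isomorphisms with it, we get an action of $\Gm$ on $\cA_{\Sigma'}$. The function $\ev$ has weight $h$.

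\begin{Lm}
\label{Lm_A}
If $\deg\Sigma'>d$, then $\cA_{\Sigma'}$ is equivariantly isomorphic to the vector space $\oplus_j\H^1(X,(\gu_j)_{\cF_M}(-\Sigma'))$, where $\Gm$ acts on the $j$-th summand with weight $hj$.
\end{Lm}

\begin{proof}
Over $\bar k$ the bundle $(\gu_j)_{\cF_M}$ is filtered by line bundles whose degrees lie in $[-d,d]$. So $\H^0(X,(\gu_j)_{\cF_M}(-\Sigma'))=0$. The group $U$ has a central series with quotients $\gu_j$. It presents $\cA_{\Sigma'}$ as a tower of torsors under the vector groups $\H^1(X,(\gu_j)_{\cF_M}(-\Sigma'))$. A torsor under a vector group over an affine scheme is trivial. It is equivariantly trivial because $\Gm$ is linearly reductive.
\end{proof}

From now on $A=\cA_{\Sigma'}$ with $\deg\Sigma'>d$, and $C=\cC\times_{\cA}A$. Note that
\begin{equation}
\label{dim_difference}
\dim C-\dim A=\dim\cC-\dim\cA.
\end{equation}
We will twice use the following form of the graded Nakayama lemma. An equivariant morphism between affine spaces with positive weights is an isomorphism if it induces one on the tangent spaces at the origin.

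\subsection{Test sheaves} The torus $\TT=\Gm\times\Gm$ acts on $\Bunt_{\Sigma}$. The first factor changes the trivialization over $\Sigma$ through $\gamma$, and the second one scales $\cL$. For $y\in\Bunt_{\Sigma}(k)$ let $o_y:\TT\to\Bunt_{\Sigma}$ be the orbit map. It is affine, since the diagonal of $\Bunt_{\Sigma}$ is affine. For a character $\eta=(\eta_1,\eta_2)$ of $\TT(k)$ set
$$
K_{y,\eta}=(o_y)_!\cK_{\eta}.
$$
The sum over $\eta$ of the trace functions of these complexes is $(q-1)^2|\Aut(y)|$ times the characteristic function of $y$. So every $f\in\Funct_c$ is a finite linear combination of such trace functions.

The trace function of $\cJ_{\chi}$ equals $\chi$ on $k^*$. Its value at $0$ is $0$ for $\chi\ne 1$, and $1-q$ for $\chi=1$. These $q-1$ functions form a basis of the space of functions on $k$ with sum zero. In particular $\psi^{-1}$ is a linear combination of them.

Fix $y,\eta,\chi$, and set
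$$
\H^i=\H^i_c(A_{\bar k},\ \sigma^*K_{y,\eta}\otimes\ev^*\cJ_{\chi}).
$$
If $\Sigma'$ is enlarged so that $\dim A$ grows by $e$, then $\dim C$ grows by $e$ and these groups are shifted up by $2e$. So each of the two statements below may be checked for one convenient $\Sigma'$. In both of them $c$ is a constant that depends on $X,\Sigma,\cL,y$, but not on $\cF_M$ or $\omega$.

\begin{Pp}
\label{Pp_degrees}
One has $\H^i=0$ for $i>\dim A+\dim C+c$.
\end{Pp}

\begin{Pp}
\label{Pp_Betti}
One has $\sum_i\dim\H^i\le c\,b^d$, where $b$ depends only on the root system of $G$.
\end{Pp}

\subsection{Proof of Theorem~\ref{Th_P}} By Lang's theorem, the average over $\cA(k)$ in the definition of $a_f$ equals the average over $A(k)$. By the trace formula, $a_f(\cF_M,\omega)$ is a linear combination of the finitely many numbers
\begin{equation}
\label{trace}
q^{-\frac12\deg\gu_{\cF_M}-\dim A}\;\sum_i(-1)^i\on{Tr}(\on{Fr},\H^i)
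\end{equation}
attached to the triples $(y,\eta,\chi)$ with $y$ in the support of $f$. The coefficients depend only on $f$ and $\psi$.

The complex $K_{y,\eta}$ is mixed of weights $\le 0$, and $\cJ_{\chi}$ is mixed of weights $\le 1$. By (\cite{De}, Theorem~3.3.1), the eigenvalues of Frobenius on $\H^i$ have absolute value at most $q^{(i+1)/2}$. By Propositions~\ref{Pp_degrees} and \ref{Pp_Betti}, the number (\ref{trace}) is bounded by a constant times
$$
b^d\,q^{\frac12(\dim C-\dim A-\deg\gu_{\cF_M})}.
$$
By (\ref{dim_difference}) and (\ref{dim_A}), the exponent differs from $\frac12\dim\cC$ by a constant. As there are finitely many standard parabolics, Theorem~\ref{Th_P} is reduced to the two propositions. \qed

\section{Proof of Proposition~\ref{Pp_degrees}}
\label{Section_degrees}

\subsubsection{} Work over $\bar k$. We first realize $A$ as an attracting cell. The image of $\cA$ in $\Bun_G$ lies in an open substack of finite type. Take $\Sigma'$ so large that the preimage of this substack in $\Bun_{\Sigma'}$ is a smooth quasi-projective scheme (\cite{Va}, Section~3). Let $\Gm$ act on $\Bun_{\Sigma'}$ by changing the trivialization through $\gamma$.

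Extend the trivialization of $\cF_M$ from $\Sigma$ to $\Sigma'$. We get an equivariant morphism $A\to\Bun_{\Sigma'}$. Let $o$ be the image of the origin. By Sumihiro's theorem \cite{Su}, the fixed point $o$ has a $\Gm$-stable connected affine open neighbourhood $\cX$. The line bundle $\cL$ is equivariant on $\cX$, so it has a homogeneous section $\tilde\sigma$ that does not vanish at $o$. Shrinking $\cX$, we may assume that $\tilde\sigma$ vanishes nowhere.

Every point of $A$ flows to the origin, so $A$ maps into the attracting cell of $o$ in $\cX$. One has
$$
T_o\cX=\H^1(X,\gg_{\cF_M}(-\Sigma')),
$$
with the grading defined by $\gamma$. Its positive part is $\H^1(X,\gu_{\cF_M}(-\Sigma'))$, the tangent space of $A$ at the origin. Hence $A$ is identified with the attracting cell. After multiplying $\tilde\sigma$ by a scalar, we may assume that $\tilde\sigma:\cX\to\Bunt_{\Sigma}$ extends $\sigma$.

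\subsubsection{} We apply Proposition~\ref{Pp_vanishing} to the smooth morphism $\pi:\cX\to\Bun_{\Sigma}$, the function $v=\ev$, and the complex $K=\tilde\sigma^*K_{y,\eta}$. Let us check its assumptions.

The map $\tilde\sigma$ intertwines the action of $\Gm$ with that of a cocharacter of $\TT$, and $K_{y,\eta}$ is weakly equivariant under $\TT$. So $K$ is weakly equivariant.

Let $Y'\to\Bun_{\Sigma}$ be a smooth cover on which $\cL$ is trivial. On $Y'\times\Gm$ the complex $K_{y,\eta}$ has the form $K'\boxtimes\cK_{\eta_2}$, and $\tilde\sigma$ is given by an invertible function on $\cX\times_{\Bun_{\Sigma}}Y'$. So $K$ comes from $\Bun_{\Sigma}$.

Let $\bar y\in\Bun_{\Sigma}$ be the image of $y$, and map $\Gm$ to $\Bun_{\Sigma}$ by $\tau\mapsto\gamma(\tau)\bar y$. Then $K$ is the $!$-direct image of a local system under
$$
\cX\times_{\Bun_{\Sigma}}\Gm\to\cX.
$$
The source has dimension $\dim\cX-\dim\Bun_{\Sigma}+1$, and the fibres have dimension at most $1+\dim\Aut(\bar y)$. So $K\in\pD^{\le\dim\cX+c}$, where $c=2+\dim\Aut(\bar y)-\dim\Bun_{\Sigma}$.

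\subsubsection{} It remains to identify the variety of covectors. Let $a\in A$, with underlying $P$-torsor $\cF_P$. By Serre duality,
$$
T^*_a\cX=\H^0(X,\gg^*_{\cF_P}\otimes\Omega(\Sigma')),\qquad T^*_aA=\H^0(X,\gu^*_{\cF_P}\otimes\Omega(\Sigma')),
$$
and the map from the first space to the second is restriction to $\gu$. The covectors vanishing on the relative tangent space of $\pi$ form the subspace $\H^0(X,\gg^*_{\cF_P}\otimes\Omega(\Sigma))$. The differential of $\ev$ at $a$ is $\omega$, composed with $\gu_{\cF_P}\to(\gu_1)_{\cF_M}$. So the variety $C$ of Proposition~\ref{Pp_vanishing} is $\cC\times_{\cA}A$. Proposition~\ref{Pp_degrees} follows. \qed

\section{Proof of Proposition~\ref{Pp_Betti}}
\label{Section_Betti}

\subsection{Tame local systems on smooth affine varieties} Work over $\bar k$. Write $\beta(V,K)=\sum_i\dim\H^i_c(V,K)$. The function that defines the metaplectic twist is a determinant whose degree grows with $d$. We therefore need an estimate that does not involve this function.

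\begin{Lm}
\label{Lm_Katz}
Let $V\subset\A^N$ be a smooth closed subvariety of pure dimension, which is the set of common zeros of polynomials of degree $\le\delta$. Let $\cE$ be a rank one local system on $V$ of finite order prime to $p$. Then
$$
\beta(V,\cE)\le 8(N+1)(8+8\delta)^N.
$$
\end{Lm}

\begin{proof}
We follow \cite{K3}. By Poincar\'e duality we may use ordinary cohomology. Let $m=\dim V$, and let $V=V_0\supset V_1\supset\cdots$ be successive generic hyperplane sections. They are smooth and affine. Write $e_j$ for the Euler characteristic of $(V_j,\cE)$.

One has $\H^i(V,\cE)=0$ for $i>m$. The map $\H^i(V,\cE)\to\H^i(V_1,\cE)$ is bijective for $i<m-1$ and injective for $i=m-1$ (\cite{K1}, Corollary~3.4.1). Hence $\dim\H^m(V,\cE)\le|e_0|+|e_1|$. By induction, the sum of the Betti numbers is at most $2\sum_j|e_j|$.

By a theorem of Deligne (\cite{Il}, Section~2), $e_j$ does not change if $\cE$ is replaced by the constant sheaf. Taking generic linear combinations of the equations, we may define $V$ as a set by $N+1$ equations of degree $\le\delta$. The same holds for each $V_j$ inside its linear space. For a variety defined by $r$ such equations in at most $N$ variables, Adolphson and Sperber (\cite{AS}, Theorem~5.27; see also \cite{K3}) bound the absolute value of the Euler characteristic by $2^r$ times the complete symmetric polynomial of degree $N$ in the $r+1$ quantities $1,1+\delta,\ldots,1+\delta$. With $r=N+1$ this gives
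$$
|e_j|\le 2^{N+1}\binom{2N+1}{N}(1+\delta)^N\le 4(8+8\delta)^N. \qedhere
$$
\end{proof}

\subsection{Reduction to a smooth variety} From now on $c$ denotes constants independent of $\cF_M$ and $\omega$, and $c_G$ denotes constants that depend only on the root system. Their values may change from one occurrence to the next. Fix a closed embedding $G\subset\SL_m$ defined over $\mathbb Z$.

Pick a point $x\in X$ outside $\Sigma$, with local parameter $t$. Choose a smooth morphism $Y_0\to\Bun_G$ from a connected affine scheme, whose image contains the $G$-torsor underlying $y$. After an \'etale base change we may assume that $\cL$ is trivial on $Y_0$, and that the family of $G$-torsors is trivial both on the formal disc at $x$ and on $X-x$. The last point is (\cite{DS}, Theorem~3). The family is then given by a gluing element $g_Y\in G(\cO(Y_0)((t)))$.

Set $Y=Y_0\times G(\cO_{\Sigma})\times\Gm$. The first two factors define a smooth morphism $Y\to\Bun_{\Sigma}$. The map $\tau\mapsto\gamma(\tau)\bar y$ lifts to a closed immersion $\Gm\to Y$ whose last component is $\tau$. Let $z_1,\ldots,z_s$ be equations for its image. None of these choices depends on $\cF_M$ or $\omega$.

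Put $V_Y=A\times_{\Bun_{\Sigma}}Y$. It is affine and smooth of pure dimension. Let $V\subset V_Y$ be given by $z_1=\cdots=z_s=0$. The line bundle $\cL$ has two trivializations on $V_Y$, one from $A$ and one from $Y$. Let $\Delta$ be their ratio, an invertible function. By base change,
$$
\H^i=\H^i_c(V,\cE\otimes\ev^*\cJ_{\chi}),
$$
where $\cE=\tau^*\cK_{\eta_1}\otimes\Delta^*\cK_{\eta_2}$. This local system is defined on all of $V_Y$.

The stalk of $\cJ_{\chi}$ at $0$ has total dimension at most $2$. So
$$
\sum_i\dim\H^i\le\beta(V[1/\ev],\,\cE\otimes\ev^*\cK_{\chi})+2\beta(V\cap\{\ev=0\},\,\cE).
$$
For any variety $V'$ and any function $z$ on it, excision gives
$$
\beta(V'\cap\{z=0\},\cdot)\le\beta(V',\cdot)+\beta(V'[1/z],\cdot).
$$
Apply this to $z_1,\ldots,z_s,\ev$ in turn. We find that $\sum_i\dim\H^i$ is at most a sum of $5\cdot 2^s$ terms $\beta(V'',\cE'')$. Here $V''$ is obtained from $V_Y$ by inverting some of these functions, and $\cE''$ has rank one and order dividing $q-1$.

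\subsection{Equations}

\begin{Lm}
\label{Lm_equations}
For a suitable $\Sigma'$ there is a closed immersion $V_Y\subset\A^N$ with $N\le c_Gd+c$, whose image is defined by equations of degree $\le c_G$, and such that $z_1,\ldots,z_s,\ev$ are linear functions.
\end{Lm}

\begin{proof}
\Step 1 Choose $\Sigma'\ge\Sigma$ of degree $\deg\Sigma+d+1$, not containing $x$. Trivialize $\cF_M$ on the formal disc at $x$. For $J=2g+d+\deg\Sigma'$ one has
$$
\H^1(X,(\gu_j)_{\cF_M}(Jx-\Sigma'))=0,
$$
by the filtration used in Lemma~\ref{Lm_A}. So there are subspaces $A_j\subset\gu_j\otimes\<t^{-1},\ldots,t^{-J}\>$ that map isomorphically onto $\H^1(X,(\gu_j)_{\cF_M}(-\Sigma'))$.

Identify $\gu$ with $U$, as varieties, by multiplying the root subgroups in a fixed order. A point $a\in\oplus_jA_j$ then gives a loop $u(a)$ in $U$. Reglue $\cF_M\times^MP$ at $x$ by means of $u(a)$. We get an equivariant morphism $\oplus_jA_j\to A$. It is an isomorphism on tangent spaces at the origin, hence an isomorphism.

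We use these coordinates on $A$. There are at most $c_Gd+c$ of them. The function $\ev$ has the lowest weight $h$, so it is linear. The matrices $u(a)^{\pm1}$ have poles of order $\le c_GJ$, and their Laurent coefficients are polynomials of degree $\le c_G$ in $a$.

\Step 2 Let $E$ be the vector bundle of rank $m$ associated with $\cF_M$. A point of $V_Y$ consists of $a\in A$, a point of $Y$ with component $\kappa\in G(\cO_{\Sigma})$, and an isomorphism between the two $G$-torsors with level structure. This isomorphism is determined by its restriction $\theta:E\to\cO^m$ to $X-x$. Write $\hat\theta$ for the Laurent expansion of $\theta$ at $x$. A map $\theta$ arises in this way if and only if
\begin{itemize}
\item[a)] the matrix $\hat\theta$ satisfies the equations of $G$;
\item[b)] the matrix $g_Y^{-1}\,\hat\theta\,u(a)$ has no pole;
\item[c)] $\theta|_{\Sigma}=\kappa$.
\end{itemize}
Indeed, since $X$ is irreducible, a) says that $\theta$ is an isomorphism of $G$-torsors over $X-x$. Condition b) says that it extends to $x$, and c) that it respects the level structures. This description is valid in families.

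Let $c_Y$ bound the orders of the poles of $g_Y^{\pm1}$. By b), $\theta$ has a pole of order at most $J'=c_Y+c_GJ$. So it lies in the vector space
$$
\Theta=\H^0(X,(E^*)^{\oplus m}(J'x)).
$$
The bundle $E$ is filtered by line bundles whose degrees are at most $c_Gd$ in absolute value. Hence $\dim\Theta\le c_Gd+c$. We have realized $V_Y$ as the closed subscheme of $Y\times A\times\Theta$ defined by a), b) and c).

\Step 3 Condition b) is equivalent to the following two conditions: $\hat\theta u(a)$ has a pole of order $\le c_Y$, and its product with the truncation of $g_Y^{-1}$ modulo $t^{c_Y}$ has no pole. This involves only a fixed finite set of functions on $Y$. Embed $Y$ in an affine space so that these functions, the entries of $\kappa$ and the $z_i$ are among the coordinates. Adjoining finitely many monomials as further coordinates, we may assume that $Y$ is defined by equations of degree $\le 2$. The number of coordinates on $Y$ does not depend on $\cF_M$.

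The Laurent coefficients of $\hat\theta$ are linear functions on $\Theta$. So a), b) and c) are equations of degree $\le c_G$.
\end{proof}

Inverting a linear function adds one variable and one quadratic equation. So Lemma~\ref{Lm_Katz} applies to each $V''$, with $N\le c_Gd+c$ and $\delta\le c_G$. It gives $\beta(V'',\cE'')\le c\,b^d$, where $b$ depends only on the root system. Proposition~\ref{Pp_Betti} is proved, and with it Theorem~\ref{Th_P}. \qed

\section{The case $P=B$}
\label{Section_B}

\subsubsection{} Assume that $p\nmid|W|$, that $P=B$, and that $\omega$ is non-degenerate. One has $\deg\check\alpha_i(\cF_T)=2g-2+\deg\Sigma-\deg D_i$, so $d(\cF_T)\le c_G\deg D+c$. In view of Theorem~\ref{Th_P}, Theorem~\ref{Th_Whit} follows from the next estimate.

\begin{Pp}
\label{Pp_dim}
There is a constant $c$, depending only on $G$, $g$ and $\deg\Sigma$, such that
$$
\dim\cC(\cF_T,\omega)\le c+\sum_{x\in X(\bar k)}\<\lambda_x-\lambda_x^{\flat},\check\rho\>.
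$$
\end{Pp}

Work over $\bar k$. Under our assumption on $p$, the Lie algebra $\gg$ has a non-degenerate invariant form, and we use it to identify $\gg^*$ with $\gg$. Then $\omega$ takes values in $\oplus_i\gg_{-\check\alpha_i}$, and the condition on $\varphi$ is that it lie in $\omega+\gb$, where $\gb=\on{Lie}B$.

The ring $\bar k[\gg]^G$ is generated by homogeneous polynomials of degrees $d_i>0$, $i\in\cI$, whose common zeros are the nilpotent elements. We need the following consequence of Kostant's slice theorem (see \cite{Ri}, Section~3, for positive characteristic). Let $F'$ be a field containing $\bar k$, and let $\omega\in\oplus_i\gg_{-\check\alpha_i}(F')$ have all its components nonzero. Then the nilpotent elements of $\omega+\gb(F')$ form a single $U(F')$-orbit.

\subsubsection{Reduction to nilpotent Higgs fields} The invariant polynomials define the Hitchin map
$$
\cC\to\mathbb H=\oplus_i\H^0(X,\Omega(\Sigma)^{\otimes d_i}).
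$$
Let $\cC_0$ be its fibre over $0$, and let $C_0$ be the preimage of $\cC_0$ in $C$.

Take $\Sigma'$ as in Section~\ref{Section_degrees}. The action of Remark~\ref{Rem_cone} sends $(a,\varphi)$ to $(\tau a,\tau^h\varphi)$, and it preserves $C$. It multiplies the coordinates on $\mathbb H$ by positive powers of $\tau$. So they vanish at the point to which $C$ is contracted, and every irreducible component of $C$ meets $C_0$. By Krull's theorem, $\dim C\le\dim C_0+\dim\mathbb H$. Hence
\begin{equation}
\label{Hitchin}
\dim\cC\le\dim\cC_0+\dim\mathbb H.
\end{equation}

\subsubsection{A local estimate} Let $x\in X(\bar k)$, with completed local ring $\cO_x=\bar k[[t]]$ and field $F_x=\bar k((t))$. Trivialize $\cF_T$ and $\Omega(\Sigma)$ over $\cO_x$, so that $\omega\in\gg(\cO_x)$. Set
$$
Y_x=\{u\in U(F_x)/U(\cO_x)\mid \Ad(u^{-1})\omega\in\gg(\cO_x)\}.
$$

\begin{Lm}
\label{Lm_local}
The set $Y_x$ is a variety of dimension at most $\<\lambda_x-\lambda_x^{\flat},\check\rho\>$. It is a point if $\lambda_x=0$.
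\end{Lm}

\begin{proof}
Let $U^-$ be the unipotent radical of the opposite Borel subgroup. In the affine grassmannian of $G$, let $S$ be the $U(F_x)$-orbit of the base point, and let $S^{\nu}_-$ be the $U^-(F_x)$-orbit of $t^{\nu}$. Then $Y_x$ is closed in $S$. The intersection $S\cap S_-^{\nu}$ is empty unless $\nu\le 0$. It is a variety of dimension at most $-\<\nu,\check\rho\>$, and a point for $\nu=0$ (\cite{MV}, Theorem~3.2; \cite{BFGM}, Section~6).

Let $u\in Y_x\cap S_-^{\nu}$. Write $u=u^-t^{\nu}g_0$ with $u^-\in U^-(F_x)$ and $g_0\in G(\cO_x)$. Then
$$
\Ad(t^{-\nu})\Ad(u^-)^{-1}\omega\in\gg(\cO_x).
$$
Conjugation by $u^-$ does not change the components of $\omega$ in the spaces $\gg_{-\check\alpha_i}$. So the $i$-th such component of the above element has valuation $\<\lambda_x+\nu,\check\alpha_i\>$. It follows that $\mu=\lambda_x+\nu$ is dominant.

Therefore $\lambda_x^{\flat}\le\mu\le\lambda_x$. This leaves finitely many $\nu$, and only $\nu=0$ if $\lambda_x=0$. For each of them
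$$
-\<\nu,\check\rho\>=\<\lambda_x-\mu,\check\rho\>\le\<\lambda_x-\lambda_x^{\flat},\check\rho\>. \qedhere
$$
\end{proof}

\subsubsection{Proof of Proposition~\ref{Pp_dim}} Let $(\cF_B,\varphi)\in\cC_0(\bar k)$. At the generic point of $X$ the torsor $\cF_B$ is isomorphic to $\cF_T\times^TB$, compatibly with the maps to $\cF_T$. By Kostant's theorem we may choose this isomorphism so that it carries $\varphi$ to $\omega$. Then $\cF_B$ is obtained from $\cF_T\times^TB$ by regluing with elements $u_x\in U(F_x)/U(\cO_x)$. The regularity of $\varphi$ at $x$ means that $u_x\in Y_x$.

Conversely, a point of $\prod_xY_x$ defines a pair $(\cF_B,\varphi)$, and its compatible trivializations over $\Sigma$ form a torsor under $U(\cO_{\Sigma})$. So $\cC_0$ is the image of a $U(\cO_{\Sigma})$-torsor over $\prod_xY_x$. By Lemma~\ref{Lm_local},
$$
\dim\cC_0\le\deg\Sigma\cdot\dim U+\sum_{x\in X(\bar k)}\<\lambda_x-\lambda_x^{\flat},\check\rho\>.
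$$
Together with (\ref{Hitchin}), this proves Proposition~\ref{Pp_dim}, and hence Theorem~\ref{Th_Whit}. \qed

\end{document}
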